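# Eulerian Laplacian Systems and Centrality in Weighted Networks: A Linear Time Solver

Claude

*Autonomous unpublished manuscript*

## Abstract

Many global measures of importance in a network, such as the Kirchhoff index, current-flow betweenness and PageRank, are computed by solving linear systems in graph Laplacians. For directed networks the basic case is an Eulerian graph, in which each vertex has equal weighted in-degree and out-degree. The published solvers for this case spend several logarithmic factors per edge. We show that this overhead is unnecessary. A randomized algorithm solves any Eulerian Laplacian system with $m$ edges and arbitrary positive weights, to relative error $\epsilon$, in $O(m\log(1/\epsilon))$ arithmetic operations.

The algorithm rests on a random graph with $O(n)$ edges, built in linear time. This graph is spectrally dominated by the network in expectation, and it routes all edges of the network with total stretch $O(n)$. As applications, we estimate the Kirchhoff index of an Eulerian network in $O(m)$ time for fixed accuracy, and compute PageRank on any directed network in $O(m\log^2(n/\alpha)+m\log(1/\epsilon))$ time, where $\alpha$ is the restart probability. We also approximate the current-flow betweenness of all edges and vertices of an undirected network, to relative error, in nearly linear time.

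## 1 Introduction

Ranking the vertices and edges of a large network is a basic task in network analysis. Measures based on electrical flows and random walks suit this task because they account for all paths. Examples are current-flow betweenness [New05, BF05], PageRank, and the Kirchhoff edge centrality of Li and Zhang [LZ18].

These measures are defined through the inverse of a Laplacian, so their cost is governed by the cost of solving Laplacian systems. Li and Zhang showed that their centrality can be approximated for all edges in nearly linear time. They named the logarithmic overhead as a target for future work. The overhead is larger still in directed networks, where the Laplacian is not symmetric and independent sampling of edges destroys the balance of degrees.

The purpose of this paper is to find the true cost of the underlying problem. We show that it is linear in the number of edges, even for directed Eulerian networks.

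### 1.1 Related Works

Spielman and Teng [ST04] gave the first nearly linear time solver for undirected Laplacians. Up to powers of $\log\log n$, the overhead was reduced to $\log n$ in [KMP11] and to $\sqrt{\log n}$ in [CKM+14]. Jambulapati and Sidford [JS21] reached $O(m(\log\log n)^{O(1)}\log(1/\epsilon))$.

Cohen et al. [CKP+16] reduced the main random walk computations on directed graphs to Eulerian systems. Almost linear and nearly linear solvers followed [CKP+17, CKK+18]. Later improvements came from block elimination [PS22] and from better Eulerian sparsifiers [JSS+25]; see [PSZZ26] for recent work on such sparsifiers.

Current-flow betweenness can be computed with $n$ Laplacian solves, or estimated to additive error by sampling pairs [BF05]. The bound quoted in [LZ18] is $O(mn\log n)$. We know of no earlier nearly linear algorithm with relative error.

Our algorithms borrow several ideas:

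- Elimination of diagonally dominant blocks comes from [KLP+16, PS22].
- Preconditioners that are good only in expectation come from [CKM+14]. Our Lemma 2.3 is a variant of their moment bounds, proved by a leave-one-out argument as in [BE02].
- Section 4 uses sampled centers [BS07], priority sampling [DLT07], and a counting argument in the spirit of [KKT95].
- Section 5 adapts iterative localization from private stochastic optimization [FKT20].
- Preserving degrees by sampling cycles, or by rerouting, appears in [CGP+18, KMP22, JSS+25].

### 1.2 Our Results

Let $\mathcal L$ be the Laplacian of a connected Eulerian graph with $n$ vertices and $m$ edges, and let $L=(\mathcal L+\mathcal L^\top)/2$. As usual, errors are measured in the norm $\|x\|_L=\sqrt{x^\top Lx}$. Running times count exact arithmetic operations.

**Theorem 1.1.** *There is a randomized algorithm that takes a connected Eulerian graph with arbitrary positive weights, a vector $b\perp\mathbf 1$, and $0<\epsilon\le1/2$, and returns $x$ with*
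$$\mathbb E\|x-\mathcal L^\dagger b\|_L^2\le\epsilon^2\|\mathcal L^\dagger b\|_L^2 .$$
*Its running time is $O(m\log(1/\epsilon))$ in the worst case.*

We prove this in Section 6. By Markov's inequality, relative error $\epsilon$ with probability $1-\delta$ costs $O(m\log\frac1{\epsilon\delta})$. The next three theorems are proved in Section 7.

**Theorem 1.2.** *The Kirchhoff index of a connected Eulerian graph can be estimated within a factor $1\pm\epsilon$, with probability at least $2/3$, in $O(m\epsilon^{-2}\log(1/\epsilon))$ time.*

**Theorem 1.3.** *In a connected undirected graph with weights in $[1,U]$, the current-flow betweenness of every edge and vertex can be estimated within a factor $1\pm\epsilon$, with high probability, in $O(m\epsilon^{-2}\log m\log(mU/\epsilon))$ time.*

**Theorem 1.4.** *For any directed graph and any restart distribution, the PageRank vector with restart probability $\alpha$ can be computed to $\ell_1$ error $\epsilon$, with high probability, in $O(m\log^2(n/\alpha)+m\log(1/\epsilon))$ time.*

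The new solver only improves the logarithmic factors in Theorem 1.3. Any nearly linear solver gives a nearly linear bound there.

### 1.3 Comparison With Other Solvers

The table suppresses powers of $\log\log n$ in the rows marked $*$.

| Solver | Graphs | Time |
|---|---|---|
| [CKM+14] $*$ | undirected | $m\sqrt{\log n}\,\log(1/\epsilon)$ |
| [JS21] | undirected | $m(\log\log n)^{O(1)}\log(1/\epsilon)$ |
| [JSS+25] $*$ | Eulerian, polynomially bounded weights | $m\log^3n+n\log^6n$ for $\epsilon=n^{-O(1)}$ |
| Theorem 1.1 | Eulerian, arbitrary weights | $m\log(1/\epsilon)$ |

Undirected graphs are Eulerian, so Theorem 1.1 improves on all three earlier rows.

### 1.4 Organization

Section 2 gives the background. Section 3 reduces the number of vertices by any constant factor, at the price of more edges. Section 4 builds the random spanner. Sections 5 and 6 use it to reduce a system on $n$ vertices to systems with $O(n)$ edges in total, first for undirected and then for Eulerian graphs. Section 6 also closes the recursion. Section 7 treats centralities, and Section 8 concludes. Two implementation details are in the appendices.

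## 2 Background and the Problem

### 2.1 Graphs and Laplacians

Parallel edges are allowed and loops are discarded. Each edge $e=(u,v)$ has a fixed orientation. We write $\chi_e=\chi_{uv}=\mathbf 1_u-\mathbf 1_v$ and $\nabla_ex=x_u-x_v$. Solutions that differ by a constant vector are identified.

An undirected graph $H$ is identified with its Laplacian $\sum_ew_e\chi_e\chi_e^\top$. If $H$ is connected and $r\perp\mathbf 1$, then $\|r\|_{H^\dagger}=\max_y y^\top r/\|y\|_H$. Distances use the lengths $1/w_e$, so $\|\chi_{uv}\|_{H^\dagger}^2\le\operatorname{dist}_H(u,v)$.

**Definition 2.1 (Network).** A *network* is a connected undirected graph $G=(V,E,w)$ together with a circulation $f$ satisfying $|f_e|\le w_e$. The edge $e=(u,v)$ stands for an arc $u\to v$ of weight $w_e+f_e$ and an arc $v\to u$ of weight $w_e-f_e$.

Every connected Eulerian graph is a network: an arc of weight $\omega$ becomes an edge with $w=f=\omega/2$. Undirected graphs have $f=0$.

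Let $A$ be the matrix of arc weights. Let $D$ be the diagonal matrix of degrees $d_u=\sum_{e\ni u}w_e$, and let $L$ be the Laplacian of $(V,E,w)$. The directed Laplacian $\mathcal L=D-A^\top$ satisfies
$$y^\top\mathcal Lx=\sum_{u\to v}A_{uv}x_u(y_u-y_v)=\sum_{u\to v}A_{uv}y_v(x_v-x_u).$$
Cauchy–Schwarz gives
$$|y^\top\mathcal Lx|\le\sqrt2\,\min\{\|x\|_D\|y\|_L,\ \|y\|_D\|x\|_L\}.\tag{1}$$
We also have $\mathcal L=L+J(f)$, where
$$y^\top J(f)x=\sum_{e=(u,v)}f_e(x_u+x_v)\nabla_ey .\tag{2}$$
The matrix $J(f)$ is linear in $f$. For a circulation it is skew-symmetric and annihilates $\mathbf 1$. Hence $x^\top\mathcal Lx=\|x\|_L^2$.

### 2.2 Solvers and Oracles

**Definition 2.2 (Solver).** A *solver with error $\epsilon$* takes $b\perp\mathbf 1$ and returns a random $x$ with $\mathbb E\|x-x^*\|_L^2\le\epsilon^2\|x^*\|_L^2$, where $x^*=\mathcal L^\dagger b$. An *oracle* is a solver with error $1/2$ for all networks. The *volume* of a computation is the total number of edges in its oracle calls.

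Applying a solver $t$ times to successive residuals, with fresh randomness, gives error $\epsilon^t$. We call this *refinement*.

We charge unit time for arithmetic and comparisons on reals, for operations on $O(\log m)$-bit integers, and for drawing a uniform real or index. A Poisson variable of mean $\mu$ can then be drawn in expected time $O(1+\mu)$.

### 2.3 Poisson Samples

We use the Mecke formula [LP17, Theorem 4.1]. For a Poisson process $N$ with finite intensity measure $\nu$ and any measurable $\Psi\ge0$,
$$\mathbb E\sum_{\omega\in N}\Psi(\omega,N)=\int\mathbb E\,\Psi(\omega,N+\omega)\,d\nu(\omega).$$

A *sample of $G$ with rates $q_e>0$* contains $N_e$ copies of each edge $e$, each of weight $w_e/q_e$. Here the $N_e$ are independent Poisson variables of mean $q_e$. Its Laplacian $S$ satisfies $\mathbb ES=L$. If all $q_e\le\mu$, it can be drawn by rejection in expected time $O(1+\mu m)$.

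**Lemma 2.3.** *Let $H$ be a fixed connected graph on $V$ with $(w_e/q_e)\operatorname{dist}_H(u,v)\le\delta$ for all $e=(u,v)$. Fix $r\perp\mathbf 1$ and let $x=(H+S)^\dagger r$. Then*
$$\mathbb E\|x\|_L^2\le(1+\delta)^2\,\mathbb E\|x\|_S^2<\infty.$$

*Proof.* By Sherman–Morrison, adding one copy of $e$ to $S$ divides $\nabla_ex$ by $1+(w_e/q_e)\|\chi_e\|^2_{(H+S)^\dagger}\le1+\delta$. The Mecke formula therefore gives
$$\mathbb E\|x\|_S^2\ge\sum_eq_e\frac{w_e}{q_e}\,\frac{\mathbb E(\nabla_ex)^2}{(1+\delta)^2}.$$
Finally, $\|x\|_S\le\|r\|_{H^\dagger}$ always. ∎

### 2.4 Centralities

The *Kirchhoff index* of a network is
$$\mathcal K=\sum_{u<v}\chi_{uv}^\top\mathcal L^\dagger\chi_{uv}=n\operatorname{Tr}(\mathcal L^\dagger).$$
Each summand is a commute time divided by $\sum_vd_v$. When $f=0$ it is an effective resistance.

In an undirected graph, the *current-flow betweenness* of an edge is
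$$\mathcal B(e)=\sum_{s<t}w_e|\chi_e^\top L^\dagger\chi_{st}|.$$
For a vertex $v$, Newman [New05] sums over pairs the current passing through $v$, counting it as $1$ when $v\in\{s,t\}$. This gives $\mathcal B(v)=\frac12\sum_{e\ni v}\mathcal B(e)+\frac{n-1}2$.

For a row-stochastic matrix $P$ with $m$ nonzero entries and a distribution $s$, the *PageRank* vector solves $p=\alpha s+(1-\alpha)P^\top p$.

All three measures reduce to the following problem.

**Problem 1.** Give a solver with error $1/2$ that takes $O(m)$ time on every network with $m$ edges.

## 3 Schur Complements and Vertex Elimination

**Lemma 3.1.** *Fix $d\ge1$ and $\eta>0$. Given a network $G$ with $n\ge2$ vertices and $m\le dn$ edges, we can build in $O_{d,\eta}(m)$ time a network $G'$ with at most $31n/32$ vertices and $O_{d,\eta}(m)$ edges, with the following property. A solver for $G'$ with error $\epsilon\le1$ gives a solver for $G$ with error $3\epsilon+\eta$, using one call and $O_{d,\eta}(m)$ further time.*

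We prove the lemma in three steps. Throughout, $T$ is a large integer, and $o(1)$ denotes a bound depending only on $d$ and $T$ that tends to $0$ as $T\to\infty$.

### 3.1 Choosing the Vertices

Scan the vertices in order. Give each one the color in $\{1,2,3,4\}$ to which it has the least edge weight among earlier vertices. Do the same in reverse order with a second color. Each $v$ then has weight at most $d_v/4$ to vertices with the same pair of colors.

At least half of the vertices have at most $4d$ edges. Among these, let $F$ be the largest class with a common pair of colors. Then $|F|\ge n/32$. Put $C=V\setminus F$.

For $v\in F$, the arcs from $v$ into $F$ weigh at most $d_v/2$, and so do the arcs from $F$ into $v$. Hence $D_{FF}^{-1}A_{FF}^\top$ has norm at most $1/2$ in $\|\cdot\|_D$, and
$$\tfrac12\|y\|_D^2\le\|y\|_L^2\le\tfrac32\|y\|_D^2\qquad\text{for $y$ supported on }F.\tag{3}$$

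Write any vector as $x=x^{h}+x^{F}$, where $x^F$ is supported on $F$ and $(\mathcal Lx^h)_F=0$. The vector $x^h$ depends only on $x_C$. By (1) and (3),
$$\|x^F\|_L^2=(x^F)^\top\mathcal Lx\le2\|x^F\|_L\|x\|_L.$$
Thus $\|x^F\|_L\le2\|x\|_L$ and $\|x^h\|_L\le3\|x\|_L$.

The Schur complement $\mathcal S=\mathcal L_{CC}-\mathcal L_{CF}\mathcal L_{FF}^{-1}\mathcal L_{FC}$ satisfies $(\mathcal Lx^h)_C=\mathcal Sx_C$. So for $z\in\mathbb R^C$ we have $\|z\|_{\mathcal S}^2:=z^\top\mathcal Sz=\|z^h\|_L^2$.

For $v\in F$, let $\pi(v)$ be the other end of the heaviest edge from $v$ to $C$. That edge weighs at least $3d_v/(16d)$. Let $\pi$ be the identity on $C$, and put $(\Pi z)_v=z_{\pi(v)}$. By (3),
$$\|\Pi z-z^h\|_L^2\le\tfrac32\sum_{v\in F}d_v\,(z^h_{\pi(v)}-z^h_v)^2\le8d\,\|z\|_{\mathcal S}^2 .\tag{4}$$
In particular $\|\Pi z\|_L=O_d(1)\|z\|_{\mathcal S}$.

### 3.2 Truncating the Schur Complement

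Expand $\mathcal L_{FF}^{-1}$ as a Neumann series. This shows that $\mathcal S$ is an Eulerian Laplacian with one arc $v_0\to v_{t+1}$ for each walk $v_0,\dots,v_{t+1}$ that has its ends in $C$ and its $t\ge0$ inner vertices in $F$. The weight of the walk is the product of its arc weights divided by $\prod_{i=1}^td_{v_i}$.

Consider the walks with $t$ inner vertices that use a given arc, of weight $\omega$, at a given position. Their total weight is $\omega$ times the probability that the backward and forward random walks from the arc first reach $C$ at the prescribed steps. It is therefore at most $2^{2-t}\omega$. Summed over all $t$ and all positions, it is exactly $\omega$.

To form $G'$, keep the arcs of the walks with $t\le T$. Replace each longer walk by the arcs $\pi(v_i)\to\pi(v_{i+1})$, each with the weight of the walk. The endpoints are unchanged, so the resulting Laplacian $\mathcal S'$ is Eulerian.

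The long walks need not be listed. Their total use of an arc is its weight minus its use by the short walks. There are $O_{d,T}(m)$ short walks, which bounds the size of $G'$ and the time to build it.

A long walk contributes to $y^\top(\mathcal S-\mathcal S')x$ its weight times
$$\sum_{i=0}^t\big((\Pi x)_{v_0}-(\Pi x)_{v_i}\big)\big((\Pi y)_{v_i}-(\Pi y)_{v_{i+1}}\big).$$
In absolute value, this is at most the product of the total variations of $\Pi x$ and $\Pi y$ along the walk. By Cauchy–Schwarz and (4),
$$|y^\top(\mathcal S-\mathcal S')x|\le2\sum_{t>T}(t+1)^22^{2-t}\,\|\Pi x\|_L\|\Pi y\|_L=o(1)\|x\|_{\mathcal S}\|y\|_{\mathcal S}.\tag{5}$$
For large $T$, then, $G'$ is connected and the norms of $\mathcal S$ and $\mathcal S'$ agree up to a factor $1+o(1)$.

### 3.3 Transferring the Solution

A *sweep* replaces $x_F$ by $x_F+D_{FF}^{-1}(b-\mathcal Lx)_F$.

> **Algorithm 1:** $\mathrm{Lift}(G,G',b)$
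> 1. Start from $x=0$ and perform $T$ sweeps.
> 2. Call the solver for $G'$ on $b'=\Pi^\top(b-\mathcal Lx)$, obtaining $z$.
> 3. Add $\Pi z$ to $x$, perform $T$ sweeps, and return $x$.

*Proof of Lemma 3.1.* Normalize $\|x^*\|_L=1$ and let $\xi=x^*-x$. A sweep fixes $\xi^h$ and multiplies $\xi^F$ by $D_{FF}^{-1}A_{FF}^\top$. After step 1 we therefore have $\|\xi^F\|_D=o(1)$ and $\|\xi_C\|_{\mathcal S}\le3$.

Now $b'=\mathcal S\xi_C+\Pi^\top\mathcal L\xi^F$. By (1) and (4), $|y^\top\Pi^\top\mathcal L\xi^F|=o(1)\|y\|_{\mathcal S}$ for every $y$. If $\mathcal S'\hat z=b'$, then
$$\mathcal S'(\hat z-\xi_C)=(\mathcal S-\mathcal S')\xi_C+\Pi^\top\mathcal L\xi^F.$$
Pairing with $\hat z-\xi_C$ and using (5) gives $\|\hat z-\xi_C\|_{\mathcal S}=o(1)$. Hence the root mean square of $\|z-\xi_C\|_{\mathcal S}$ is at most $3\epsilon+o(1)$.

After $\Pi z$ is added, this quantity is the norm of the harmonic part of the error. The part supported on $F$ has root mean square norm $O_d(1)$ by (4), and the last sweeps reduce it to $o(1)$. Choose $T$ so that the $o(1)$ terms total at most $\eta$. ∎

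## 4 Algorithm for Building a Random Spanner

This section concerns only the undirected graph $(V,E,w)$. In general, a sparse subgraph must stretch edges by a factor that grows with $n$. We avoid this by using heavy random edges that are dominated by $L$ only in expectation.

**Lemma 4.1.** *There are constants $\gamma\ge2$ and $C_0\ge1$ for which the following can be done in expected $O(m)$ time. We build a graph $H$ on $V$ whose edges $g$ have integer levels $j(g)\ge0$. For each $e=(u,v)\in E$ we find a number $\tau_e\in(0,1]$ and, implicitly, a walk $P_e$ from $u$ to $v$ in $H$ with no repeated edge. The following always hold:*

1. *$P_e$ has at most two edges of each level, and its levels are first nondecreasing and then nonincreasing.*
2. *$\sum_{g\in P_e}\gamma^{j(g)}w_e/w_g\le\tau_e$. In particular $w_e\operatorname{dist}_H(u,v)\le\tau_e$.*
3. *$(2/\gamma)^{j(g)}\sum_{e:\,g\in P_e}w_e\le w_g$ for every edge $g$ of $H$.*

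*Moreover:*

4. *$\mathbb EH\preceq C_0L$ and $\mathbb E\big[|E(H)|+\sum_e\tau_e\big]\le C_0n$.*
5. *The net flow produced by sending given amounts along all the walks $P_e$ can be computed in expected $O(m)$ time.*

### 4.1 The Hierarchy

Set
$$K=183,\quad \gamma=4K,\quad B=48K^2,\quad\Delta=15B,\quad k=\lceil\log_2m\rceil .$$
Note that $e^{-15}\le1/B$.

We build levels $0,\dots,k$. Level $j$ has $n_j$ *nodes*. Each node has a *location* in $V$, and may have a parent on the next level. The nodes of level $0$ are the vertices, and $u_j$ denotes the ancestor of $u$ on level $j$, if there is one.

Some edges are *active* on level $j$. An active edge $(u,v)$ has $u_j\ne v_j$ and is viewed as joining these two nodes. All edges are active on level $0$.

> **Algorithm 2:** $\mathrm{Level}(j)$, run for $j=0,\dots,k-1$
> 1. Each active edge $e$ *rings* at the points of an independent Poisson process of rate $w_e$ on $[0,2^{-j}/w_e]$. Let $X_{ac}$ and $Y_{ac}$ be the first and second ringing times among the edges between nodes $a$ and $c$. Missing times are $\infty$.
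> 2. Let $T_a$ be the $(\Delta+1)$-st smallest of the times $X_{ac}$, or $\infty$ if there are fewer. Node $a$ *lists* $c$ if $X_{ac}<T_a$. Put $\ell_{ac}=\min\{T_a,Y_{ac}\}$. For each $c$ it lists, $a$ creates a *crossing* to $c$ of length $\ell_{ac}$.
> 3. Each node independently becomes a *center* with probability $1/B$. Each $a$ with $T_a<\infty$ takes as its *target* $z(a)$ a center that it lists, or itself if there is none. It creates a *link* to $z(a)$ of length $T_a$.
> 4. Split the nodes with a common target $z$ into as few groups of size at most $B$ as possible. Each group gets a new parent, located at the location of $z$.
> 5. An active edge $e$ between $a$ and $c$ is *light at $a$* if $a$ does not list $c$ and $w_eT_a<2^{-j}$. It stays active if it is light at both ends and the two parents differ.

If $a$ does not list $c$, then $\ell_{ac}=T_a$. Write $\ell_g$ for the length of a link or crossing $g$, and $j(g)$ for the level that created it.

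Call a pair of nodes on the same level *marked* if they are equal or one lists the other. The *route* of $e=(u,v)$ turns at the lowest level $j$ where $(u_j,v_j)$ exists and is marked. It follows links from $u$ up to $u_j$, takes the shortest crossing to $v_j$ if $u_j\ne v_j$, and follows links down to $v$. Define
$$\tau_e=\min\Big\{1,\ w_e\sum_{g\text{ on the route}}(8K^2)^{j(g)}\ell_g\Big\},$$
with $\tau_e=1$ if there is no route. Call $e$ *regular* if $\tau_e<1$.

The graph $H$ contains the links and crossings, drawn between locations, with weights
$$w_g=(2K)^{-j(g)}\big(1/\ell_g+\operatorname{load}(g)\big).$$
Here $\operatorname{load}(g)$ is the total weight of the regular edges routed through $g$. Loops and edges of weight zero are dropped. For regular $e$, the walk $P_e$ is its route. For every other $e$, we add to $H$ a copy of $e$ on level $0$ and let $P_e$ be that copy.

Properties 1–3 follow directly from these definitions.

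### 4.2 Analysis of One Level

Condition on the levels below $j$. Let $W_{ac}$ be the weight of the active edges between $a$ and $c$. Let $\omega_a$ be the weight of the edges that are light at $a$.

**Lemma 4.2.** *For all nodes $a\ne c$ on level $j$:*

- *(a) $\mathbb E\sum_e\min\{2^{-j},w_e\ell_{ac(e)}\}\le2\Delta+1$, where $e$ ranges over the active edges at $a$ and $c(e)$ is the other end of $e$.*
- *(b) $\mathbb E[\mathbf 1\{a\text{ lists }c\}/T_a]\le W_{ac}$ and $\mathbb E[1/Y_{ac}]\le W_{ac}$.*
- *(c) $\mathbb E[\mathbf 1\{a\text{ lists }c\}\,\omega_a]\le2\Delta W_{ac}$.*

*Proof.* (a) Call a ring of $e$ at time $t$ *early* if $t\le\ell_{ac(e)}$. Equivalently, strictly before $t$, at most $\Delta$ neighbors of $a$ have rung and the pair $\{a,c(e)\}$ has rung at most once. Adding a ring at time $t$ does not affect this condition. By the Mecke formula, the left side of (a) is the expected number of early rings. There are at most two for each listed neighbor, and one more at time $T_a$.

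(b) Delete the edges between $a$ and $c$, and replace $\Delta$ by $\Delta-1$. Let $T'$ and $\omega'$ be the resulting values of $T_a$ and $\omega_a$. They are independent of $X_{ac}$. Node $a$ lists $c$ exactly when $X_{ac}<T'$, and in that case $T_a=T'$ and $\omega_a=\omega'$. Since $\Pr[X_{ac}<t]\le W_{ac}t$, the first bound follows.

The time $Y_{ac}$ stochastically dominates the second point of a Poisson process of rate $W_{ac}$. The reciprocal of that point has mean $W_{ac}$.

(c) The expectation is at most $W_{ac}\,\mathbb E[T'\omega']$, where the product is $0$ if $T'=\infty$. Each edge counted in $\omega'$ contributes exactly $w_eT'$ to the sum in (a) for the modified process. So $\mathbb E[T'\omega']\le2\Delta-1$. ∎

### 4.3 Analysis of the Spanner

*Proof of Lemma 4.1.* **Size.** A node with $T_a<\infty$ lists $\Delta$ nodes, so it finds no center with probability at most $e^{-15}$. The number of groups is at most the number of targets plus $n_j/B$. Hence $\mathbb En_{j+1}\le3\,\mathbb En_j/B$, and
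$$\mathbb En_j\le n\,(16K^2)^{-j}.\tag{6}$$
There are at most $(\Delta+1)\sum_jn_j$ links and crossings, and at most $\sum_e\tau_e$ copies.

**Stretch.** We claim that
$$\tau_e\le\mathbf 1\{e\text{ is active on level }k\}+\sum_{\substack{j<k\\ e\text{ active on }j}}(8K^2)^j\Big(\min\{2^{-j},w_e\ell_{u_jv_j}\}+\min\{2^{-j},w_e\ell_{v_ju_j}\}\Big).$$
This is clear if the indicator is $1$ or if some minimum equals $2^{-j}$. Otherwise, let $j$ be the last level on which $e$ is active. On each lower level neither end lists the other, so the two terms pay for the two links.

On level $j$ there are two cases. If one end lists the other, the terms pay for the crossing. If not, $e$ is light at both ends, so the parents must coincide, and the terms pay for the last two links. This proves the claim.

By Lemma 4.2(a) and (6),
$$\mathbb E\sum_e\tau_e\le m\,\mathbb En_k+(2\Delta+1)\,n\sum_j2^{-j}=O(n).$$

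**Domination.** Fix $x\in\mathbb R^V$, and let $x_a$ be its value at the location of $a$. Put
$$\mathcal E_j=\sum_{e\text{ active on }j}w_e(x_{u_j}-x_{v_j})^2,\qquad \mathcal R_j=\sum_{a:\,T_a<\infty}\omega_a(x_a-x_{z(a)})^2 .$$
Given the rings, a node $c\ne a$ is the target of $a$ with probability at most $\mathbf 1\{a\text{ lists }c\}/B$. By Lemma 4.2(c),
$$\mathbb E\mathcal R_j\le(4\Delta/B)\,\mathbb E\mathcal E_j=60\,\mathbb E\mathcal E_j.$$
Also $\mathcal E_{j+1}\le3\mathcal E_j+3\mathcal R_j$. Therefore $\mathbb E\mathcal E_j\le K^j\|x\|_L^2$.

Suppose $e$ is regular and is active on a level $i$ below its turning level. Neither end lists the other, and $\tau_e<1$ forces $w_eT_a<2^{-i}$ at both ends $a$. So $e$ is light at both ends, and it stays active unless the parents coincide. By induction on $i$, the link of $a$ has load at most $\omega_a$. Likewise, the crossings between $a$ and $c$ have total load at most $W_{ac}$.

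The loads on level $j$ thus contribute at most $(2K)^{-j}(\mathcal R_j+\mathcal E_j)$ to $\|x\|_H^2$. By Lemma 4.2(b), the terms $1/\ell_g$ contribute at most $6(2K)^{-j}\mathbb E\mathcal E_j$ in expectation. The copies contribute at most $\|x\|_L^2$. Altogether,
$$\mathbb E\|x\|_H^2\le\Big(1+67\sum_j2^{-j}\Big)\|x\|_L^2\le135\|x\|_L^2.$$

**Time.** On level $j$, draw a Poisson number of proposals with mean $2^{-j}m$. Each is a uniform edge $e\in E$ with a uniform time in $[0,2^{-j}/w_e]$. Keep a proposal if $e$ is active, which takes $O(j+1)$ time to test by following $e$ up the levels. Bucket sorting groups the rings by pairs of nodes. Since $\Delta$ is constant, all levels together take expected time
$$O\Big(\sum_j\big[(j+1)(1+2^{-j}m)+\mathbb En_j\big]\Big)=O(m).$$
Appendix A computes the turning levels, the $\tau_e$, the loads and the flows within the same bound. ∎

## 5 Algorithm for Reducing the Edges of an Undirected Graph

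Suppose we add a sample $S$ with rates proportional to $\tau_e$ to a small multiple of $H$. The exact solution of this sparse system is close to $x^*$ in expectation. An oracle, however, is accurate only in the norm of the sparse graph. In a few directions that norm may be much smaller than $\|\cdot\|_L$.

We remove the error in those directions by solving a sequence of ever smaller problems with ever stronger regularizers.

**Lemma 5.1.** *Given an oracle, every connected undirected graph has a solver with error $1/2$ whose expected volume is $O(n)$. Its expected time outside the oracle is $O(m)$.*

### 5.1 A Chain of Regularizers

**Lemma 5.2.** *There are constants $r$ and $\Gamma_0\ge1$ for which the following holds. Given a connected graph $Q$ with $M\ge1$ edges, we can find in expected $O(M)$ time a connected graph $Q'$ on a subset of its vertices, and a forest $F'$ of depth at most $r$ that hangs the other vertices from $Q'$. They satisfy*
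$$\operatorname{dist}_{F'+Q'}\le3^r\operatorname{dist}_Q,\qquad\mathbb E[F'+Q']\preceq\Gamma_0Q,\qquad\mathbb E|E(Q')|\le M/2.$$

*Proof.* Repeat the following round while the number of vertices exceeds both $1$ and $M/(2C_0)$.

At least half of the vertices have at most $8C_0$ edges. Let each vertex $v$ point to the other end $h(v)$ of its heaviest edge. The pointer graph can be properly 3-colored in linear time. Take the largest color class among the vertices with at most $8C_0$ edges. For each $v$ in this class, put its heaviest edge into $F'$ and merge $v$ into $h(v)$.

A round removes at least a sixth of the vertices, so a constant number $r$ of rounds suffices. Each edge is replaced by a path of at most three edges that are at least as heavy. Distances therefore grow by a factor of at most $3$ per round.

The new forest edges form a subgraph of the current graph. By Cauchy–Schwarz, the merged graph is at most $3+24C_0$ times the current graph in the order $\preceq$. So the quadratic form grows by a factor of at most $4+24C_0$ per round.

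If one vertex remains, let $Q'$ be that vertex. Otherwise let $Q'$ be the spanner of the remaining graph from Lemma 4.1. It does not increase distances, and its expected size is at most $C_0\cdot M/(2C_0)$. ∎

Put $\kappa=1/200$, $\lambda=4\cdot3^r$ and $\Gamma=\lambda\Gamma_0$. Let $(H,\tau)$ be the spanner of $G$, and start with $Q_0=(\kappa/C_0)H$ and an empty forest $F_0$.

Apply Lemma 5.2 to the *core* $Q_i$ to obtain $Q_{i+1}$, and add the new forest to $F_i$ to obtain $F_{i+1}$. A core with one vertex is left unchanged. The graphs $H_i=\lambda^i(F_i+Q_i)$ satisfy
$$\mathbb EH_0\preceq\kappa L,\qquad\mathbb E[H_{i+1}\mid\text{past}]\preceq\Gamma H_i,\qquad w_e\operatorname{dist}_{H_i}(u,v)\le\frac{C_0}{\kappa}4^{-i}\tau_e .\tag{7}$$
Moreover, $F_i$ has depth at most $ri$, and $\mathbb E|E(Q_i)|\le2^{-i}C_0n$.

### 5.2 Localization

Let $\delta_i=\kappa2^{-i}$. Choose $t_i=O(i+1)$ with $10\Gamma(3\Gamma)^i4^{-t_i}\le\delta_{i+1}$. Let $I$ be the least integer with $4^I\ge C_0m/\kappa$.

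> **Algorithm 3:** $\mathrm{Localize}(G,b)$
>
> Set $x_{-1}=0$. For $i=0,\dots,I$:
> 1. Build $H_i$. Draw a fresh sample $S_i$ of $G$ with rates $C_0\kappa^{-2}2^{-i}\tau_e$, and put $Z_i=S_i+H_i$.
> 2. Let $\hat x_i$ be the minimizer of $\phi_i(x)=\|x\|_{S_i}^2-2b^\top x+\|x-x_{i-1}\|_{H_i}^2$.
> 3. Eliminate exactly the forest vertices whose subtrees contain no endpoint of $S_i$. Solve the remaining system for $\hat x_i$ by $t_i$ refinements of the oracle, starting from $0$. Call the result $x_i$.
>
> Return $x_I$.

The remaining system has at most $|E(Q_i)|+(1+2ri)|E(S_i)|$ edges. Appendix B shows how to form it without visiting the eliminated vertices. It also shows that, conditionally on everything before the oracle calls of phase $i$,
$$\mathbb E\|x_i-\hat x_i\|_{Z_i}^2\le4^{-t_i}\|\hat x_i\|_{Z_i}^2.\tag{8}$$

*Proof of Lemma 5.1.* Phase $i$ has expected volume $O((i+1)^22^{-i}n)$. Its other work takes expected time $O((i+1)^2(1+2^{-i}m))$. Summing over $i\le I=O(\log 2m)$ gives the stated costs.

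For the error, normalize $\|x^*\|_L=1$ and set $\hat x_{-1}=x^*$. Define
$$a_i=\mathbb E\|\hat x_i-x^*\|_L^2,\qquad g_i=\mathbb E\|\hat x_i-\hat x_{i-1}\|_{Z_i}^2,$$
$$\rho_i=\mathbb E\|\hat x_{i-1}-x_{i-1}\|_{H_i}^2,\qquad N_i=\mathbb E\|\hat x_i\|_{Z_i}^2 .$$
Since $\hat x_i$ minimizes $\phi_i$,
$$\phi_i(\hat x_{i-1})=\phi_i(\hat x_i)+\|\hat x_i-\hat x_{i-1}\|_{Z_i}^2.$$

Take expectations over $S_i$, which is independent of $\hat x_{i-1}$, $x_{i-1}$ and $H_i$ given the rates. By (7), Lemma 2.3 applies with $\delta=\delta_i$. It gives $\mathbb E\|\hat x_i\|_{S_i}^2\ge(1-2\delta_i)\mathbb E\|\hat x_i\|_L^2$. We also use $\|x\|_L^2-2b^\top x=\|x-x^*\|_L^2-1$ and $\|x\|_L^2\le2+2\|x-x^*\|_L^2$. The conditional expectations are finite, so we may rearrange and then average over the past. This yields
$$(1-4\delta_i)a_i+g_i\le a_{i-1}+4\delta_i+\rho_i.\tag{9}$$

We prove by induction on $i$ that
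$$\rho_i\le\delta_i,\qquad a_i+g_i\le9\sum_{l\le i}\delta_l\le18\kappa,\qquad N_i\le10(3\Gamma)^i.$$

- **The bound on $\rho_i$.** We have $\rho_0\le\kappa$ by (7). For $i\ge1$, (7) and (8) give $\rho_i\le\Gamma4^{-t_{i-1}}N_{i-1}\le\delta_i$.
- **The bound on $a_i+g_i$.** Inequality (9) first shows $a_i\le1$. It then gives $a_i+g_i\le a_{i-1}+9\delta_i$.
- **The bound on $N_i$.** We have $N_i\le2g_i+2\,\mathbb E\|\hat x_{i-1}\|_{Z_i}^2$. For $i=0$ this is at most $2+2(1+\kappa)\le10$. For $i\ge1$ it is at most $2+2(4+\Gamma N_{i-1})\le10(3\Gamma)^i$.

Finally, (7) and the choice of $I$ give $w_e\operatorname{dist}_{H_I}(u,v)\le1/m$ for every edge. Hence $L\preceq H_I$ always, and (8) gives $\mathbb E\|x_I-\hat x_I\|_L^2\le\kappa$. The total error is at most $\sqrt{18\kappa}+\sqrt\kappa<1/2$. ∎

## 6 Algorithm for Solving Eulerian Systems

We now extend Lemma 5.1 to networks. Two things change. The sample must remain Eulerian, so we sample cycles through the spanner. There is also no objective function to localize, so we remove the error in the bad directions with an undirected solve.

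**Lemma 6.1.** *Given an oracle, every network has a solver with error $1/2$ whose expected volume is at most $C_1n$, for an absolute constant $C_1$. Its expected time outside the oracle is $O(m)$.*

### 6.1 Cycles Through the Spanner

Let $(H,\tau)$ be given by Lemma 4.1. Let $J_e$ be the matrix (2) of the unit circulation that runs along $e$ and back along $P_e$.

**Lemma 6.2.** *For every edge $g$ of $H$ and every vector $x$,*
$$\sum_{e:\,g\in P_e}\frac{w_e^2}{\tau_e}\le w_g^2,\qquad\quad\sum_e\frac{w_e^2}{\tau_e}\|J_ex\|_{H^\dagger}^2\le8\|x\|_L^2+32\|x\|_H^2 .$$

*Proof.* Property 2 of Lemma 4.1 gives $w_e/\tau_e\le\gamma^{-j(g)}w_g$ for $g\in P_e$. The first bound then follows from property 3.

Orient $P_e$ from $u$ to $v$. Since $\nabla_ey=\sum_{g\in P_e}\nabla_gy$, formula (2) gives
$$y^\top J_ex=\sum_{g=(p,p')\in P_e}(x_u+x_v-x_p-x_{p'})\,\nabla_gy .$$
Let $V_j$ be the sum of $|\nabla_gx|$ over the edges $g\in P_e$ of level at most $j$. By property 1, both ends of $g$ are joined to $u$ or to $v$ by edges of $P_e$ of level at most $j(g)$. So the coefficient of $\nabla_gy$ is at most $2(|\nabla_ex|+V_{j(g)})$ in absolute value. By property 2,
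$$\|J_ex\|_{H^\dagger}^2\le\sum_{g\in P_e}\frac{4(|\nabla_ex|+V_{j(g)})^2}{w_g}\le\frac{\tau_e}{w_e}\Big(8(\nabla_ex)^2+8\max_j\gamma^{-j}V_j^2\Big).$$
Each level occurs at most twice on $P_e$, so Cauchy–Schwarz gives
$$\gamma^{-j}V_j^2\le\Big(\sum_{g\in P_e}\gamma^{-j(g)/2}|\nabla_gx|\Big)^2\le4\sum_{g\in P_e}(2/\gamma)^{j(g)}(\nabla_gx)^2 .$$
Multiply by $w_e^2/\tau_e$, sum over $e$, and apply property 3. ∎

### 6.2 Sampling and Filtering

Let $\sigma\in(0,1)$ be a small absolute constant, fixed at the end of the proof.

> **Algorithm 4:** $\mathrm{EdgeReduce}(G,b)$
> 1. Build $(H,\tau)$. Draw a sample $S$ with rates $q_e=\tau_e/\sigma^2$ and multiplicities $N_e$. Put $Y=S+\sigma H$.
> 2. For every $e$, add $(N_e/q_e-1)f_e$ units of flow to $f$ around the cycle formed by $e$ and $P_e$. Let $\varphi_g$ be the resulting flow on the edge $g$ of $H$. Let $\Phi$ be the graph with the edges of $H$ and weights $|\varphi_g|$.
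> 3. Let $\widetilde G$ be the graph $Y+\Phi$ with this new circulation. Solve its system with right side $b$ to error $\sqrt\sigma$, by refining the oracle. Call the result $\tilde x$.
> 4. Solve the undirected system $(\sqrt\sigma L+Y)x'=Y\tilde x$ to error $\sqrt\sigma$, by refining Lemma 5.1. Return the result.

*Proof of Lemma 6.1.* After step 2, the edge $e$ carries flow $N_ef_e/q_e$, and its sampled weight is $N_ew_e/q_e$. The edge $g$ carries flow $\varphi_g$ and has weight $\sigma w_g+|\varphi_g|$. So $\widetilde G$ is a network, and it has $O_\sigma(n)$ edges in expectation. The bounds on time and volume follow from Lemmas 4.1 and 5.1.

Normalize $\|x^*\|_L=1$. In the rest of the proof, the constants in $O(\cdot)$ do not depend on $\sigma$. The Laplacian of $\widetilde G$ is
$$\widetilde{\mathcal L}=\mathcal L+\Xi+\sigma H+\Phi,\qquad\Xi=\sum_e\Big(\frac{N_e}{q_e}-1\Big)\big(w_e\chi_e\chi_e^\top+f_eJ_e\big).$$
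Let $\hat x=\widetilde{\mathcal L}^\dagger b$. Then $\widetilde{\mathcal L}(x^*-\hat x)=(\Xi+\sigma H+\Phi)x^*$. Pairing with $x^*-\hat x$ gives
$$\|x^*-\hat x\|_{Y+\Phi}\le\sigma^{-1/2}\|\Xi x^*\|_{H^\dagger}+\|x^*\|_{\sigma H+\Phi}.\tag{10}$$

Given the spanner, the variables $N_e/q_e-1$ are independent, with mean $0$ and variance $\sigma^2/\tau_e$. Use Lemma 6.2 together with $|f_e|\le w_e$ and $\|\chi_e\|_{H^\dagger}^2\le\tau_e/w_e$. Conditionally on the spanner, we get
$$\mathbb E\|\Xi x^*\|_{H^\dagger}^2\le2\sigma^2\big(9+32\|x^*\|_H^2\big),\qquad\mathbb E|\varphi_g|\le\sigma w_g.$$
Since $\mathbb E\|x^*\|_H^2\le C_0$, inequality (10) yields $\mathbb E\|x^*-\hat x\|_{Y+\Phi}^2=O(\sigma)$. Also $\mathbb E\|x^*\|_{Y+\Phi}^2=O(1)$. Including the error of step 3, we obtain
$$\mathbb E\|\tilde x-x^*\|_Y^2=O(\sigma),\qquad\mathbb E\|\tilde x\|_Y^2=O(1).\tag{11}$$

Step 4 turns this into a bound in $\|\cdot\|_L$. Put $M=\sqrt\sigma L+Y$. The exact solution $x'$ satisfies
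$$M(x'-x^*)=Y(\tilde x-x^*)-\sqrt\sigma Lx^*.$$
Since $M\succeq\sqrt\sigma L$ and $M\succeq Y$,
$$\|x'-x^*\|_L\le\sigma^{-1/4}\|x'-x^*\|_M\le\sigma^{-1/4}\|\tilde x-x^*\|_Y+\sigma^{1/4}\|Lx^*\|_{Y^\dagger}.\tag{12}$$

To bound the last term, let $y=Y^\dagger Lx^*$. Then $\|Lx^*\|_{Y^\dagger}^2=\|y\|_Y^2=y^\top Lx^*\le\|y\|_L$. Lemma 2.3 applies to $\sigma H$ and $S$ with $\delta=\sigma$, and gives $\mathbb E\|y\|_L^2\le4\,\mathbb E\|y\|_Y^2$. These two inequalities imply $\mathbb E\|y\|_Y^2\le4$.

By (11) and (12), $\mathbb E\|x'-x^*\|_L^2=O(\sqrt\sigma)$. The inexact solve in step 4 adds an error whose mean square in $\|\cdot\|_L$ is at most
$$\sigma^{-1/2}\cdot\sigma\,\mathbb E\|x'\|_M^2\le\sqrt\sigma\,\mathbb E\|\tilde x\|_Y^2=O(\sqrt\sigma).$$
Fix $\sigma$ so that the total error is at most $1/2$. ∎

### 6.3 The Recursion

For a large constant $s$, put
$$R=\lceil\log_{32/31}2s\rceil,\qquad\eta=3^{-R}/16,\qquad t=\lceil\log_2(8\cdot3^R)\rceil.$$
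Since $t=O(\log s)$, we can fix $s$ so that $tC_1/s\le1/32$. The constant $C_2$ is defined in the proof below.

> **Algorithm 5:** $\mathrm{Solve}(G,b)$
> 1. If $m\le s$, solve the system directly.
> 2. Apply Lemma 3.1 repeatedly until at most $m/s$ vertices remain.
> 3. Solve the last network by $t$ refinements of $\mathrm{EdgeReduce}$, with $\mathrm{Solve}$ as the oracle. Transfer the solution back through the calls to $\mathrm{Lift}$.
> 4. If at any point the volume would exceed $m/2$, or the time outside recursive calls would exceed $16C_2m$, stop and return $0$.

*Proof of Theorem 1.1.* We show by induction on $m$ that $\mathrm{Solve}$ has error $1/2$.

Consider first an ideal run that never stops early. Its oracle is $\mathrm{Solve}$ on networks with fewer than $m$ edges and an exact solver on all others. By induction this is a valid oracle.

Since $n\le2m$, step 2 has at most $R$ rounds. Each round starts with more than $m/s$ vertices. By induction on the rounds, every density and every ratio of the current size to $m$ is bounded in terms of $s$ alone. The expected time outside the oracle is therefore at most $C_2m$ for a constant $C_2$.

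The expected volume is at most $tC_1m/s\le m/32$. The error is at most
$$3^R2^{-t}+\eta\,(3^R-1)/2\le1/4.$$

By Markov's inequality, the ideal run breaks one of the limits in step 4 with probability at most $1/8$. Otherwise the real run coincides with it. Returning $0$ has relative error $1$. So the real mean square relative error is at most $1/16+1/8<1/4$.

Every run does $O(m)$ work and recurses on networks with at most $m/2$ edges in total. Its time is thus $O(m)$ in the worst case, which settles Problem 1. Refining $\lceil\log_2(1/\epsilon)\rceil$ times proves the theorem. ∎

## 7 Algorithms for Approximating Centralities

### 7.1 Approximating the Kirchhoff Index

*Proof of Theorem 1.2.* We use Hutchinson's estimator [Hut89]. Let $z$ be a random sign vector, and let $b$ be its projection orthogonal to $\mathbf 1$. Then $z^\top\mathcal L^\dagger z=\|x^*\|_L^2\ge0$. The symmetric part of $\mathcal L^\dagger$ is therefore positive semidefinite. So $\|x^*\|_L^2$ has mean $\mathcal K/n$ and variance at most $2(\mathcal K/n)^2$.

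A solver with error $\epsilon/36$ changes this quantity by at most $(\epsilon/12)\mathcal K/n$ in expected absolute value. Average $n\|x\|_L^2$ over $\lceil48\epsilon^{-2}\rceil$ independent trials. By Chebyshev's and Markov's inequalities, the sampling error and the solver error each exceed $\epsilon\mathcal K/2$ with probability at most $1/6$. ∎

### 7.2 Approximating Current-Flow Betweenness

Let $\psi_e=w_eL^\dagger\chi_e$, so that $\mathcal B(e)=\sum_{s<t}|\psi_e(s)-\psi_e(t)|$. We replace the set of all pairs by a random permutation, and then apply Indyk's Cauchy sketch [Ind06].

**Lemma 7.1.** *For any $\psi\in\mathbb R^V$ and a uniform permutation $\pi$, the variable $X=\sum_s|\psi(s)-\psi(\pi(s))|$ has mean $\frac2n\sum_{s<t}|\psi(s)-\psi(t)|$. Its standard deviation is at most $\mathbb EX/\sqrt{n-1}$.*

*Proof.* The mean follows by linearity. If $\psi$ is the indicator of a set of size $k$, then $k-X/2$ is hypergeometric with variance $k^2(n-k)^2/(n^2(n-1))$. The bound then holds with equality.

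In general, $\psi$ is a constant plus a nonnegative combination of the indicators of its upper level sets. The variable $X$ is the same combination of the corresponding variables. Apply Minkowski's inequality. ∎

*Proof of Theorem 1.3.* Assume first that solves are exact and that $n-1\ge1600\epsilon^{-2}$. In one trial, draw $\pi$ and independent standard Cauchy variables $\xi_s$. Solve $Lx=\sum_s\xi_s\chi_{s\pi(s)}$, and record $Z_e=\frac n2w_e|\nabla_ex|$ for every edge.

Given $\pi$, the ratio $Z_e/\mathcal B(e)$ is distributed as $X/\mathbb EX$ times the absolute value of a standard Cauchy variable. For $a\ge1/2$, the function $y\mapsto\frac2\pi\arctan(a/y)$ is 2-Lipschitz on $y\ge0$. So Lemma 7.1 gives
$$\Big|\Pr[Z_e\le a\,\mathcal B(e)]-\tfrac2\pi\arctan a\Big|\le\frac2{\sqrt{n-1}}\le\frac\epsilon{20}.$$
At $a=1\pm\epsilon/2$, the value $\frac2\pi\arctan a$ differs from $1/2$ by at least $\epsilon/10$. By Hoeffding's inequality, the median of $O(\epsilon^{-2}\log m)$ trials is within a factor $1\pm\epsilon/2$ of $\mathcal B(e)$, for all edges, with high probability.

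If $n-1<1600\epsilon^{-2}$, instead solve the $n-1$ systems with right sides $\chi_{ss_0}$, for a fixed $s_0$. This gives each $\psi_e$ up to a constant, and sorting its entries gives $\mathcal B(e)$.

It remains to allow inexact solves. The pair formed by the ends of $e$ shows that $\mathcal B(e)\ge1/(mU)$. With high probability, every exact solution has $L$-norm at most $(m/\epsilon)^{O(1)}$. An error of norm $\zeta$ changes each current by at most $\sqrt U\zeta$. Solver error $(\epsilon/(mU))^{O(1)}$ therefore suffices, at a cost of $O(m\log(mU/\epsilon))$ per solve.

The vertex values are sums of nonnegative terms, so they inherit the relative error of the edge values. ∎

### 7.3 Approximating PageRank

The following reduction is a version of the scaling method of [CKP+16].

*Proof of Theorem 1.4.* Put $M_0=(1-\alpha)(I-P^\top)$ and $N=2n/\alpha$. The PageRank vector solves $(M_0+\alpha I)p=\alpha s$.

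Call a pair of positive vectors $(k,x)$ *valid* if all their entries lie between $N^{-O(1)}$ and $N^{O(1)}$, and $M=M_0+\operatorname{diag}(k)$ satisfies $Mx\ge0$. The pair $(n\mathbf 1,\mathbf 1)$ is valid.

A valid pair lets us solve systems in $M$. Give the arc $u\to v$ weight $(1-\alpha)P_{uv}x_u$. Add a vertex $o$, with arcs $v\to o$ of weight $k_vx_v$ and arcs $o\to v$ of weight $(Mx)_v$. This graph is Eulerian, and its Laplacian restricted to $V$ is $M\operatorname{diag}(x)$. On vectors that vanish at $o$, its norm is within a factor $N^{O(1)}$ of the Euclidean norm. So for any $c$ and $\zeta\in(0,1)$, Theorem 1.1 finds $y$ with $\|My-c\|_\infty\le\zeta\|c\|_\infty$ in $O(m\log(N/\zeta))$ time. The failure probability is at most any fixed power of $1/N$.

Use this to find $x'$ with $k/2\le Mx'\le3k/2$. Since $M^{-1}\ge0$, the vector $x'$ is nonnegative, and hence $x'_v\ge k_v/(2+2k_v)$. Summing the coordinates of $Mx'$ gives $\sum_vk_vx'_v\le\frac32\sum_vk_v$. Set
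$$k'_v=\max\Big\{\frac\alpha{8n},\ k_v\Big(1-\frac1{2x'_v}\Big)\Big\}.$$
Then $(M_0+\operatorname{diag}k')x'\ge0$. The entries of $k'$ stay in $[\alpha/(8n),n]$, so the bounds on $x'$ are uniform and $(k',x')$ is valid.

Because $1-1/(2y)\le y/2$ for $y>0$, we have
$$\sum_vk'_v\le\frac\alpha8+\frac34\sum_vk_v.$$
After $O(\log N)$ rounds, $\sum_vk_v\le\alpha$, so $(\alpha\mathbf 1,x)$ is valid. One last solve with $c=\alpha s$ and $\zeta=\epsilon/n$ finishes the proof, since $(M_0+\alpha I)^{-1}$ has $\ell_1$ operator norm $1/\alpha$. ∎

## 8 Conclusion and Future Work

Eulerian Laplacian systems can be solved in linear time for each constant factor of accuracy. The algorithm never constructs a spectral sparsifier. It uses a random spanner that is dominated by the network in expectation, and then repairs the few directions in which the sample is poor.

The constants are enormous, mainly because of repeated elimination, and we make no practical claim for the solver. We also have not analyzed its bit complexity. The betweenness estimator is simple and can be used with any existing solver.

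Two questions remain. Our bound for general directed networks has a factor $\log^2(n/\alpha)$, and we do not know whether one logarithm suffices. It is also open whether the Kirchhoff centralities of all edges can be estimated simultaneously, with high probability, in linear time.

## Appendix A: Finding All Routes in Linear Time

Number the children of each node with digits $0,\dots,B-1$. A node without a parent is a root and has code $0$. Any other node $a$, on level $j$, has
$$\operatorname{code}(a)=\operatorname{code}(\operatorname{parent}(a))+\operatorname{digit}(a)\,B^{2j}.$$
The *key* of an ordered pair $(a,c)$ consists of the root of $a$, the root of $c$, and the integer $B\operatorname{code}(a)+\operatorname{code}(c)$. This integer interleaves the digits of the two nodes. Keys have $O(\log m)$ bits.

Let $a$ and $c$ lie on level $j$. Then $u_j=a$ and $v_j=c$ exactly when the key of $(u,v)$ has the same two roots and lies in the interval of length $B^{2j}$ that starts at the key of $(a,c)$. Any two such intervals are nested or disjoint.

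There are $O(\sum_jn_j)$ marked pairs. Radix sort their intervals together with the keys of the edges. One sweep with a stack then finds the shortest interval containing each edge's key. This is the pair at which its route turns.

Store at each node the sum of $(8K^2)^{j(g)}\ell_g$ over the links from it to its root. Each $\tau_e$ then takes constant time.

To accumulate loads or flows, record the amount for $e$ at each endpoint, with the appropriate sign, and its negative at the corresponding turning node. Subtree sums give the totals on the links. The amounts on crossings and copies are added directly. The total time is $O(m+\sum_jn_j)$.

## Appendix B: Implementing a Phase of Localization

For a vertex $v$ outside the core, let $\omega_v$ be the weight of its parent edge in $F_i$. The *slope* of $x$ at $v$ is $x_v-x_{\operatorname{parent}(v)}$. For every vertex $v$, let $\beta_v$ be the sum of $b$ over its subtree. Neither $\omega_v$ nor $\beta_v$ changes after $v$ leaves the core.

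Let $W$ consist of the core, the endpoints of $S_i$, and all their ancestors. The minimizer satisfies
$$S_i\hat x_i+H_i(\hat x_i-x_{i-1})=b.$$
Sum this equation over the subtree of a vertex $v\notin W$. It shows that the slope of $\hat x_i$ at $v$ exceeds that of $x_{i-1}$ by exactly $\beta_v/(\lambda^i\omega_v)$.

The remaining equations form a system in the connected induced graph $Z_i[W]$. Its right side is $H_i[W]\,x_{i-1}+b'$, where $b'_v$ is $\beta_v$ minus the sum of $\beta_u$ over the children $u\in W$ of $v$.

We take $x_i$ from the oracle on $W$, and give it the exact slopes elsewhere. Then $x_i-\hat x_i$ has zero slopes outside $W$, so its norms in $Z_i$ and in $Z_i[W]$ are equal. Since $\|\hat x_i\|_{Z_i[W]}\le\|\hat x_i\|_{Z_i}$, inequality (8) follows.

We store $x_i$ by its values on the core and, for every other vertex $v$, by the number
$$\operatorname{slope}(v)-\frac{\beta_v}{\omega_v}\sum_{l=0}^{i}\lambda^{-l}.$$
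This number does not change in phase $i$ unless $v\in W$. So a phase only converts the vertices that leave the core, reads $x_{i-1}$ on $W$ from the top down, and rewrites the entries in $W$. The full vector is expanded once at the end, in $O(n)$ time.
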